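\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}
\newtheorem{rem1}{Remark}[section]
\newtheorem{lem1}{Lemma}[section]
\newtheorem{cor1}{Corollary}[section]
\newtheorem{prop1}{Proposition}[section]
\newtheorem{thm1}{Theorem}[section]
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bA}{\mathbb{A}}

\begin{document}
\title{Inverse spectral theory of Schr\"odinger operators\\ on a spherical lune}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We show that on a spherical lune of almost any angle, the entire Dirichlet spectrum of a Schr\"odinger operator and the odd part of its potential can locally be prescribed independently of each other. In particular, the Laplacian on this compact two-dimensional domain has isospectral deformations by square integrable potentials which depend on an arbitrary function of two variables. The proof rests on asymptotics which hold for all large eigenvalues, uniformly on bounded sets of potentials.
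\end{abstract}

\section{Introduction}
This paper is about the Dirichlet spectrum of Schr\"odinger operators $L(q):=-\Delta+q$ on a spherical lune $\Omega$, the part of the unit sphere between two meridians which meet at an angle $\pi/\alpha$, $\alpha>1/2$. For real $q\in L^2(\Omega)$ we denote the eigenvalues, repeated according to multiplicity, by
\[\mu_1(q)\leq\mu_2(q)\leq\mu_3(q)\leq\dots\;.\]
We assume throughout that
\begin{align}\label{dioph}
\inf_{j\geq1}\; j^{1+\eta}\operatorname{dist}(\alpha j,\mathbb{Z})>0\qquad\forall\,\eta>0 .
\end{align}
This holds for almost every $\alpha$ and, by Roth's theorem, for every irrational algebraic $\alpha$. The lune is symmetric about the equator and about its middle meridian. We call a function \textit{even} if it is invariant under both reflections, and \textit{odd} if it is orthogonal to all even functions. Our first main result says that the odd part of the potential and the spectrum can be chosen separately.

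\begin{thm1}\label{thmA}
Let $\gamma>1/2$. Let $v\in H^1(\Omega)$ be real and odd, and let $\delta=(\delta_k)_{k\geq1}$ be a real sequence with $|\delta|_\gamma:=\sup_k k^\gamma|\delta_k|<\infty$.

(i) If $\|v\|_{H^1}+|\delta|_\gamma$ is less than a positive constant depending only on $\alpha$ and $\gamma$, then there is a real even $u\in L^2(\Omega)$ such that
\begin{align}\label{main}
\mu_k(u+v)=\mu_k(0)+\delta_k
\end{align}
for all $k\geq1$. The function $u$ depends real analytically on $(v,\delta)$ and vanishes for $(v,\delta)=(0,0)$.

(ii) Without any smallness assumption, there is a real even $u\in L^2(\Omega)$ such that \eqref{main} holds for all but finitely many $k$.
\end{thm1}

\noindent With $\delta=0$ one obtains a family of potentials isospectral to zero, parametrized by a function of two variables. With $\delta$ supported at one index, one moves a single eigenvalue and keeps all the others fixed.

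\begin{rem1}
On an interval, the description of the Dirichlet spectra and of the isospectral manifolds is the subject of the book of P\"oschel and Trubowitz \cite{PT}. In higher dimensions the known results mostly point towards rigidity; see \cite{ERT} for flat tori and \cite{GK} for negatively curved surfaces. On a rectangle one can deform potentials $q_1(x_1)+q_2(x_2)$ by means of \cite{PT}. But if the squared ratio of the sides is irrational, there is no isospectral deformation through potentials whose even periodic extensions are analytic \cite{ER}. Isospectral families on certain manifolds with torus actions are constructed in \cite{GS}. For the problem of prescribing finitely many eigenvalues see \cite{CdV}, \cite{KM}. Existence theorems with a whole prescribed spectrum were obtained by Dubrovskii, Sadovnichii and their coauthors for high powers of the Laplacian on a rectangle. We know of no earlier example of a compact domain of dimension at least two on which all eigenvalues of $-\Delta+q$ can be varied independently.
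\end{rem1}

\noindent The other results require some notation. In Mercator coordinates, $\Omega$ is the strip $t\in\mathbb{R}$, $0<\phi<\pi/\alpha$, with the metric $h^2(dt^2+d\phi^2)$, where $h(t):=1/\cosh t$. We use the inner product $\langle f,g\rangle=\frac{\alpha}{\pi}\iint f\bar g\,h^2dt\,d\phi$. Separation of variables (cf. \cite{Gr}) gives an orthonormal basis of eigenfunctions of $L(0)$,
\[\psi_a=\sqrt2\,\sin(\alpha m\phi)\,y_a(t),\qquad a=(m,n)\in\bA:=\mathbb{Z}_{\geq1}\times\mathbb{Z}_{\geq0},\]
with $y_a$ as in Section \ref{squares} and with eigenvalues
\[\mu_a^0=\nu_a^2-\tfrac14,\qquad \nu_a:=\alpha m+n+\tfrac12 .\]
These are simple. If $\mu_a^0=\mu_k(0)$ we write $\mu_a(q)$ for $\mu_k(q)$ and $\delta_a$ for $\delta_k$. Counting lattice points shows that $k$ is then comparable to $\nu_a^2$. For $q\in L^2(\Omega)$ put
\[[q]_a:=\langle q,\psi_a^2\rangle,\qquad F_j(t):=h(t)\,\frac\alpha\pi\int_0^{\pi/\alpha}q(t,\phi)\cos(\alpha j\phi)\,d\phi\quad(j\in\mathbb{Z}).\]
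Then $\langle q,q\rangle=\sum_{j\in\mathbb{Z}}\|F_j\|^2$, where $\|\cdot\|$ stands for the norm of $L^2(\mathbb{R},dt)$, and below also for that of $\ell^2$. Fix $0<\epsilon\leq10^{-3}$ and let $s:=\frac12+\epsilon$, $\langle j\rangle:=1+|j|$. We denote by $\cH\subset L^2(\Omega)$ the Banach space of real potentials with
\[\|q\|_{\cH}:=\sup_j\,\langle j\rangle^{s}\|F_j\|+\sup_j\|F_j\|_{H^{2/5}(\mathbb{R})}+\sup_a\,\nu_a^{1/5}\,|[q]_a|<\infty,\]
and by $\cH_\mathbb{C}$ its complexification. The last term plays the role of the usual normalization $\int_0^1q\,dx=0$ in one dimension. It vanishes for odd $q$, since $\psi_a^2$ is even. If $q\in H^1(\Omega)$, then $hq$ is in $H^1$ of the flat strip, so the odd functions in $H^1(\Omega)$ embed continuously in $\cH$. The space also contains every smooth function which vanishes near the two vertices and has mean zero along all parallels and meridians; see Remark \ref{smoothrem}.

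\begin{thm1}\label{thmB}
For any $R>0$ there is $\nu_*$ with the following property. If $q\in\cH_\mathbb{C}$, $\|q\|_{\cH}\leq R$ and $\nu_a\geq\nu_*$, then $L(q)$ has exactly one eigenvalue in the disc $|z-\mu_a^0|\leq\nu_a^{-1/10}$. It is simple, analytic in $q$, and equal to $\mu_a(q)$ for real $q$. Denoting it by $\mu_a(q)$ in general, one has for any $\eta>0$
\[\mu_a(q)=\mu_a^0+\langle q,\psi_a^2\rangle+O\big(\nu_a^{-1/2+\eta}\big)\]
uniformly for $\|q\|_{\cH}\leq R$.
\end{thm1}

\begin{rem1}
Theorem \ref{thmB} is modelled on the asymptotics of the Dirichlet eigenvalues $\mu_n$ and the Floquet exponents $\kappa_n$ proved by Kappeler, Schaad and Topalov \cite{KST}. Those express the spectral coordinates through the Fourier coefficients of $q$, up to errors of higher order which are uniform on bounded sets. In contrast to flat tori of dimension at least two, no resonant eigenvalues have to be left out here.
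\end{rem1}

\noindent Theorem \ref{thmA} is derived from a normal form which also covers large potentials. The odd part of $q$ takes the place of the $\kappa_n$'s.

\begin{thm1}\label{thmC}
(i) For any $q\in\cH$ there is a unique $\Phi(q)\in\cH$ which has the same odd part as $q$ and satisfies
\[\mu_a(q)=\mu_a^0+\langle\Phi(q),\psi_a^2\rangle\qquad\forall\,a\in\bA .\]
The map $\Phi-\mathrm{id}$ sends bounded sets to relatively compact sets.

(ii) There is an open and dense set $\cG\subset\cH$, containing $0$, such that $\Phi$ is a real analytic diffeomorphism near each point of $\cG$. For any $q\in\cH$, one has $\tau q\in\cG$ for all but finitely many $\tau\in[0,1]$.
\end{thm1}

\begin{cor1}\label{corD}
Near any $q\in\cG$, a potential in $\cH$ is determined by its spectrum and its odd part. The potentials isospectral to $q$ form, near $q$, the graph of a real analytic map from the odd to the even functions in $\cH$.
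\end{cor1}

\begin{rem1}
The potentials we construct lie in $\cH$. We do not prove that they are bounded or smooth, nor do we determine the whole range of $\Phi$.
\end{rem1}

\noindent The general plan, uniform asymptotics followed by the inverse function theorem and the Fredholm alternative, is that of \cite{PT}. Three facts make it work on the lune. First, $\nu_a$ is linear in $a$, so \eqref{dioph} keeps the eigenvalues apart. The rigid spacing of linear spectra is well known \cite{BT}, and a formal relative of Corollary \ref{corD} is the theorem of Guillemin and Uribe \cite{GU} on symmetric nonresonant semiclassical wells. Second, for each $m$ the squares $hy_a^2$ are exactly orthogonal in an inner product which does not depend on $m$. This inverts the map $q\mapsto([q]_a)$ on even functions. The size of the error in Theorem \ref{thmB} is not small enough to apply this inverse. The third fact closes the gap: the main part of the error varies slowly with $n$.

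\noindent Section \ref{squares} treats the squares and products of the $y_a$. We prove Theorem \ref{thmB} in Section \ref{asym}, study its error term in Section \ref{nonlin}, and deduce the remaining results in Section \ref{proofs}. Appendix A contains the facts on Wilson polynomials which we use, and Appendix B the consequences of \eqref{dioph}.

\section{Squares of eigenfunctions}\label{squares}
In this section $\beta>1/2$ is a parameter and all constants are independent of $\beta$ and $n$. Let $x:=\tanh t$, so that $h^2=1-x^2$, $x'=h^2$ and $h'=-xh$. For $n\geq0$ put
\[\nu_n:=\beta+n+\tfrac12,\qquad p_n:=\sqrt{n(n+2\beta)},\qquad w_n:=\Big(\frac{\nu_n}{n+1}\Big)^{1/4}\geq1 .\]
Note that $(n+1)\nu_n\leq p_{n+1}^2\leq2(n+1)\nu_n$. Let $y_n$ be the positive multiple of $h^\beta C_n^{\beta+1/2}(x)$ with $\int y_n^2h^2dt=1$, where $C_n^{\lambda}$ is the Gegenbauer polynomial. For $\beta=\alpha m$ and $a=(m,n)$ we write $y_a$, $w_a$ for $y_n$, $w_n$. The classical formulas for these polynomials (\cite{Sz}, Section 4.7) say that the $y_n$ form an orthonormal basis of $L^2(h^2dt)$ and that
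\begin{align}
y_n''&=\big(\beta^2-(\nu_n^2-\tfrac14)h^2\big)y_n,\label{ode}\\
y_n'+(\nu_n-\tfrac12)xy_n&=\sqrt{\nu_n/\nu_{n-1}}\;p_n\,y_{n-1},\label{down}\\
-y_n'+(\nu_n+\tfrac12)xy_n&=\sqrt{\nu_n/\nu_{n+1}}\;p_{n+1}\,y_{n+1}.\label{up}
\end{align}
Terms containing $p_0=0$ are absent. Multiplying \eqref{ode} by $y_n$ and integrating gives
\begin{align}\label{flat}
\|y_n\|\leq\nu_n/\beta .
\end{align}
We are interested in the even functions
\[e_n:=hy_n^2,\qquad f_n:=\nu_n^{-1/2}e_n .\]

\begin{lem1}\label{reclem}
With $\vartheta_n:=(\nu_n-\frac12)/\sqrt{\nu_{n-1}\nu_n}$,
\begin{align}\label{rec}
-f_n''=(p_n^2+p_{n+1}^2)f_n-\vartheta_np_n^2f_{n-1}-\vartheta_{n+1}p_{n+1}^2f_{n+1}.
\end{align}
\end{lem1}
\begin{proof}
Let $l=\nu_n-\frac12$ and $Y=y_n^2$. By \eqref{ode}, $2(y_n')^2=Y''-2(\beta^2-l(l+1)h^2)Y$. Square \eqref{down} and \eqref{up}, multiply them by $l/\nu_n$ and $(l+1)/\nu_n$ respectively, and add. As $l^3+(l+1)^3=2\nu_n(l^2+l+1)$, the result is
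\[Y''-2xY'+\big(2x^2+2l(l+1)-2\beta^2\big)Y=\frac{l\,p_n^2}{\nu_{n-1}}\,y_{n-1}^2+\frac{(l+1)p_{n+1}^2}{\nu_{n+1}}\,y_{n+1}^2 .\]
Now multiply by $\nu_n^{-1/2}h$ and use the identities $(hY)''=h(Y''-2xY'+(2x^2-1)Y)$ and $2l(l+1)+1-2\beta^2=p_n^2+p_{n+1}^2$.
\end{proof}

\noindent Let $\hat f(\xi)=\int f(t)e^{-i\xi t}dt$ and $\varpi(\xi):=\xi\tanh(\pi\xi/2)$. In Appendix A we deduce the following from \eqref{rec}.

\begin{prop1}\label{orth}
One has $\hat f_n=\hat f_0\cdot P_n(\xi^2)$ with a real polynomial $P_n$ of degree $n$, where $\hat f_0>0$ and $e^{|\xi|}\hat f_0\in L^2(\mathbb{R})$. Moreover
\[\frac12\int_\mathbb{R}\hat f_n\hat f_k\,\varpi\,d\xi=\begin{cases}1&n=k,\\0&n\neq k.\end{cases}\]
\end{prop1}

\noindent Polynomials are dense in $L^2$ of any measure with an exponential moment. Hence $g\mapsto\sum g_n\hat f_n$ is a unitary map from $\ell^2$ onto the even functions in $L^2(\frac12\varpi\,d\xi)$. Let $J\geq0$ be the selfadjoint operator on $\ell^2$ which corresponds to multiplication by $\xi^2$. For the same reason, finite sequences are a form core of $J$, and on them $J$ is the Jacobi matrix in \eqref{rec}. Since $0\leq(\vartheta_n-1)p_n^2\leq C$ for $n\geq1$, we get on the form domain
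\begin{align}\label{form}
\Big|\,\|J^{1/2}g\|^2-\mathcal{D}(g)^2\Big|\leq C\|g\|^2,\qquad \mathcal{D}(g)^2:=\sum_{n\geq1}p_n^2|g_n-g_{n-1}|^2 .
\end{align}

\begin{lem1}\label{inv}
For any $\delta\in\ell^2$ there is a unique even function $T_\beta\delta\in L^2(\mathbb{R})$ with $\int (T_\beta\delta)\,e_n\,dt=\delta_n$ for all $n\geq0$. It is real if $\delta$ is real, and
\begin{align}
\|T_\beta\delta\|_{H^r}^2&\leq C\sum_n\nu_n^{2r}w_n^{-2}|\delta_n|^2\qquad(0\leq r\leq\tfrac12).\label{T1}
\end{align}
If $\delta$ is a finite sequence and $g_n=\nu_n^{-1/2}\delta_n$, then also
\begin{align}
\|T_\beta\delta\|^2&\leq C\|g\|\big(\|g\|+\mathcal{D}(g)\big).\label{T2}
\end{align}
\end{lem1}
\begin{proof}
If an even $F\in L^2$ is orthogonal to all $e_n$, then all moments of $\hat F\hat f_0$ vanish. As $e^{|\xi|}\hat F\hat f_0$ is integrable, $F=0$. This proves uniqueness.

For a finite sequence $\delta$ define $F$ by $\hat F=\pi\varpi\sum g_n\hat f_n$. By Plancherel's identity and Proposition \ref{orth}, $\int Ff_n\,dt=g_n$, as required. Since $\varpi\leq|\xi|$,
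\[\|F\|_{H^r}^2\leq C\big\|(1+J)^{(2r+1)/4}g\big\|^2 .\]
For $r=0$, the Cauchy--Schwarz inequality and \eqref{form} give \eqref{T2}. By \eqref{form} we also have $1+J\leq C\operatorname{diag}(p_{n+1}^2)$ in the sense of forms. The Heinz inequality allows us to raise this to the power $r+\frac12\leq1$. So $\|F\|^2_{H^r}\leq C\sum p_{n+1}^{2r+1}\nu_n^{-1}|\delta_n|^2$, which implies \eqref{T1}. General $\delta$ are reached by a limit.
\end{proof}

\begin{lem1}\label{L4}
$\|e_n\|\leq Cw_n\log(2\nu_n)$.
\end{lem1}
\begin{proof}
For $\Xi\geq1$ let $g$ be the image of the $n$'th unit vector under the spectral projection of $J$ for $[0,\Xi^2]$. Then
\[g_n=\|g\|^2=\frac12\int_{|\xi|\leq\Xi}\hat f_n^2\,\varpi\,d\xi\leq1,\]
and $\mathcal{D}(g)\leq C\Xi\|g\|$ by \eqref{form}. For any integer $N\geq1$, one of $g_n,\dots,g_{n+N-1}$ has modulus at most $N^{-1/2}\|g\|$. Therefore
\[g_n\leq N^{-1/2}\|g\|+CN^{1/2}p_{n+1}^{-1}\,\Xi\,\|g\| .\]
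If $\Xi\leq p_{n+1}$ we take $N=\lceil p_{n+1}/\Xi\rceil$. Thus $\|g\|^2\leq C\min(1,\Xi/p_{n+1})$ for all $\Xi\geq1$. Now sum over dyadic $\Xi$, and use $\varpi\geq c\min(\xi^2,|\xi|)$ and $\nu_n/p_{n+1}\leq w_n^2$. For $0<\zeta\leq1$ this gives
\[2\pi\|e_n\|^2\leq2\zeta\|e_n\|_{L^1}^2+Cw_n^2\big(\zeta^{-2}+\log(2\nu_n)\big),\]
where the first term accounts for $|\xi|\leq\zeta$. Splitting the $L^1$ norm at $|t|=t_0:=2\log(2\nu_n)$ and using \eqref{flat}, we find $\|e_n\|_{L^1}\leq\sqrt{2t_0}\,\|e_n\|+2$. The choice $\zeta=1/(4t_0)$ finishes the proof.
\end{proof}

\noindent The next lemma shows that a matrix element changes little when both degrees are raised by one. A tilde marks the quantities belonging to a second pair $(\tilde\beta,\tilde n)$, and we abbreviate $y=y_n$, $y_+=y_{n+1}$, $\nu=\nu_n$.

\begin{lem1}\label{shift}
Let $\Lambda\geq1$, $|\tilde\beta-\beta|\leq\Lambda$, $|\tilde\nu-\nu|\leq\Lambda$ and $n\geq4\Lambda$. If $F\in L^2(\mathbb{R})$ and $\hat F$ is supported in $[-\Lambda,\Lambda]$, then
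\[\Big|\int Fh\,(y_+\tilde y_+-y\tilde y)\,dt\Big|\leq C\,\frac{\Lambda}{n}\,\|F\|\,\big(\|hy\tilde y\|+\|hy_+\tilde y\|\big).\]
\end{lem1}
\begin{proof}
Write \eqref{up} as $cy_+=kxy-y'$, where $k=\nu+\frac12$ and $c^2=\frac{\nu}{\nu+1}(k^2-\beta^2)$. Multiply this by its counterpart with tildes, and eliminate $y'\tilde y'$ by means of \eqref{ode}. With $\omega=\tilde\nu-\nu$ one gets
\[c\tilde c\,(y_+\tilde y_+-y\tilde y)=\tfrac12(y\tilde y)''-kx(y\tilde y)'+\omega x(cy_+-kxy)\tilde y+(A+Bh^2)\,y\tilde y,\]
where
\[A=k\tilde k-\tfrac12(\beta^2+\tilde\beta^2)-c\tilde c,\qquad B=\tfrac12(\omega^2-k-\tilde k).\]
Each of $c^2$, $\tilde c^2$ and $k\tilde k-\frac12(\beta^2+\tilde\beta^2)$ equals $k^2-\beta^2+O(\nu\Lambda)$, and $c\tilde c$ lies between $c^2$ and $\tilde c^2$. Hence $A$, $B$, $\omega c$ and $\omega k$ are all $O(\nu\Lambda)$. Integrate the identity against $hF$ and move the derivatives to $hF$. Since
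\[\|h^{-1}(hF)''\|+k\|h^{-1}(xhF)'\|\leq C\nu\Lambda\|F\|,\]
the right hand side is at most $C\nu\Lambda\|F\|(\|hy\tilde y\|+\|hy_+\tilde y\|)$. Finally $\tilde n\geq n/2$ and $\tilde\nu\geq\nu/2$, so $c\tilde c\geq n\nu/C$.
\end{proof}

\noindent We return to the lune. For $a=(m,n)$ and $b=(\tilde m,\tilde n)$ put $e_{ab}:=hy_ay_b$. The matrix of $q$ in the basis $(\psi_a)$ is the symmetric matrix
\begin{align}\label{matrix}
V_{ab}:=\langle q\psi_a,\psi_b\rangle=\int\big(F_{\tilde m-m}-F_{\tilde m+m}\big)e_{ab}\,dt,\qquad V_{aa}=[q]_a .
\end{align}
A potential is even iff $F_j=0$ for odd $j$ and $F_j$ is an even function for even $j$.

\begin{cor1}\label{kernel}
If $q\in L^2(\Omega)$ is even and $[q]_a=0$ for all $a$, then $q=0$.
\end{cor1}
\begin{proof}
By \eqref{matrix} and Lemma \ref{inv}, $F_{2m}=F_0$ for all $m\geq1$. As $\|F_{2m}\|\to0$, all $F_j$ vanish.
\end{proof}

\noindent Given $\delta=(\delta_a)_{a\in\bA}$ with rows $\delta_{m,\cdot}\in\ell^2$, we denote by $E\delta$ the even potential with
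\[F_{\pm2m}=-T_{\alpha m}\delta_{m,\cdot}\quad(m\geq1),\qquad F_j=0\quad\text{otherwise},\]
provided that it lies in $L^2(\Omega)$. Then $[E\delta]_a=\delta_a$, and \eqref{T1} yields
\begin{align}\label{Ebound}
\|E\delta\|_{\cH}\leq C\sup_a\,\nu_a^{1+\epsilon}|\delta_a| .
\end{align}

\begin{rem1}\label{smoothrem}
Let $q$ be smooth up to the boundary, zero near the vertices, and of mean zero along all parallels and meridians. Then $F_0=0$ and $F_{2m}=G_m'$, where the $G_m$ are supported in a fixed compact set and are $O(m^{-2})$ in $C^3$. By \eqref{ode}, $(\partial_t^3-4\beta^2\partial_t)y_a^2=-4\mu_a^0\,h\,e_{aa}'$ with $\beta=\alpha m$. Integration by parts gives $[q]_a=\int G_me_{aa}'\,dt=O(\nu_a^{-2})$. Hence $q\in\cH$.
\end{rem1}

\section{Asymptotics of $\mu_a$}\label{asym}
In this section we prove Theorem \ref{thmB}. Here and in Section \ref{nonlin}, $q\in\cH_\mathbb{C}$ satisfies $\|q\|_{\cH}\leq R$, and $0<\eta\leq\epsilon/100$ is arbitrary. Constants may depend on $\alpha,\epsilon,\eta$ and $R$. Given $a=(m,n)$, we write the other points of $\bA$ as $b=(m+j,n+l)$ and put
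\[\omega:=\nu_b-\nu_a=\alpha j+l,\qquad\text{so that}\qquad\mu_b^0-\mu_a^0=\omega(2\nu_a+\omega).\]
Let $\Theta_0:=1$ and $\Theta_j:=1/\operatorname{dist}(\alpha j,\mathbb{Z})$ for $j\neq0$. Define
\[S_j(a):=\sum_{l}\frac{\|e_{ab}\|^2}{|\mu_a^0-\mu_b^0|},\]
the sum being over those $l$ for which $b\in\bA\setminus\{a\}$.

\begin{lem1}\label{Slem}
For all $m\geq1$, $j\in\mathbb{Z}$ and $\rho\geq1$,
\[\Big(\sum_{n:\;\nu_a\geq\rho}S_j(a)^2\Big)^{1/2}\leq C\,\Theta_j\,\rho^{-1/2+\eta}.\]
\end{lem1}
\begin{proof}
It suffices to treat the range $\rho\leq\nu_a<2\rho$. There $\nu_a+\nu_b$ is comparable to $\rho+|\omega|$. By Lemma \ref{L4},
\[\|e_{ab}\|^2\leq\|e_{aa}\|\,\|e_{bb}\|\leq Cw_aw_b(\rho+|\omega|)^{\eta/4}.\]
For fixed $l$, summation over $n$ gives $\sum w_a^4\leq C\rho\log(2\rho)$ and $\sum w_b^4\leq C(\rho+|\omega|)\log(2\rho)$. So the $l$'th term of $S_j(a)$, as a sequence in $n$, has $\ell^2$ norm at most
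\[C\rho^{1/4}\,|\omega|^{-1}(\rho+|\omega|)^{-3/4+\eta/2}.\]
At most two values of $l$ have $|\omega|<1$, and for them $|\omega|^{-1}\leq\Theta_j$. The sum over all other $l$ is at most $C\rho^{-1/2+\eta/2}\log(2\rho)$.
\end{proof}

\noindent Introduce the second order term of perturbation theory and its majorant,
\[\sigma_a:=\sum_{b\neq a}\frac{V_{ab}^2}{\mu_a^0-\mu_b^0},\qquad\Sigma_a:=\sum_{b\neq a}\frac{|V_{ab}|^2}{|\mu_a^0-\mu_b^0|}.\]
As $2m+j\geq|j|$, \eqref{matrix} gives $|V_{ab}|\leq2R\langle j\rangle^{-s}\|e_{ab}\|$. By Lemma \ref{Slem} and Lemma \ref{small} (i), for each $m$,
\begin{align}\label{Sigma}
\Big(\sum_{n:\;\nu_a\geq\rho}\Sigma_a^2\Big)^{1/2}\leq C\rho^{-1/2+\eta},\qquad\text{in particular}\qquad\Sigma_a\leq C\nu_a^{-1/2+\eta}.
\end{align}

\begin{proof}[Proof of Theorem \ref{thmB}]
The embedding $H^1_0(\Omega)\subset L^4(\Omega)$ is compact. Hence the $L(q)$, $q\in L^2(\Omega)$, are defined by closed sectorial forms on $H^1_0(\Omega)$ and form an analytic family with compact resolvents (\cite{Ka}, Section VII.4).

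Fix $a$ with $\nu_a$ large. Put $d_a:=\nu_a^{-1/10}$ and $d_b:=|\mu_b^0-\mu_a^0|$ for $b\neq a$. A number $z$ is an eigenvalue of $L(q)$ iff $G(z)+B$ has a nontrivial kernel in $\ell^2(\bA)$, where
\[G(z):=\operatorname{diag}\Big(\frac{\mu_b^0-z}{d_b}\Big),\qquad B_{bc}:=\frac{V_{bc}}{\sqrt{d_bd_c}} .\]
By Lemma \ref{small} (ii), $d_a/d_b\leq C\nu_a^{-1/11}$ for $b\neq a$. We claim that
\begin{align}\label{Bnorm}
\|B\|_{\ell^2\to\ell^2}\leq C\nu_a^{-1/10}.
\end{align}
The diagonal entry $|[q]_b|/d_b$ is at most $C\nu_a^{-1/5}/d_a$ if $\nu_b\geq\nu_a/2$, and at most $C\nu_a^{-2}$ otherwise. For $b\neq c$ we have $|\mu_b^0-\mu_c^0|\leq d_b+d_c$. Therefore, by \eqref{Sigma} and Lemma \ref{small} (iii),
\[\sum_{b\neq c}|B_{bc}|^2\leq\sum_{b\neq c}\frac{|V_{bc}|^2}{|\mu_b^0-\mu_c^0|}\Big(\frac1{d_b}+\frac1{d_c}\Big)=2\sum_b\frac{\Sigma_b}{d_b}\leq C\nu_a^{-2/5+\eta}.\]
This proves \eqref{Bnorm}.

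On the circle $|z-\mu_a^0|=d_a$ all diagonal entries of $G(z)$ have modulus at least $1/2$. So this circle lies in the resolvent set of $L(\tau q)$ for all $0\leq\tau\leq1$. It therefore encloses exactly one eigenvalue $z=\mu_a(q)$ of $L(q)$, which is simple and analytic in $q$. For real $q$ the number of eigenvalues of $L(\tau q)$ below $\mu_a^0+d_a$ does not depend on $\tau$, so the two definitions of $\mu_a(q)$ agree.

Let $Q$ be the matrix obtained from $G(z)+B$ by deleting the row and the column with index $a$. It differs by $O(\nu_a^{-1/11})$ in norm from the diagonal matrix with entries $\operatorname{sign}(\mu_b^0-\mu_a^0)$, and so does $Q^{-1}$. As $G(z)+B$ has a kernel, its Schur complement vanishes:
\[z=\mu_a^0+[q]_a-\sum_{b,c\neq a}\frac{V_{ab}}{\sqrt{d_b}}\,(Q^{-1})_{bc}\,\frac{V_{ca}}{\sqrt{d_c}} .\]
Since $\sum_{b\neq a}|V_{ab}|^2/d_b=\Sigma_a$, we conclude that
\begin{align}\label{rem}
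r_a(q):=\mu_a(q)-\mu_a^0-[q]_a=\sigma_a+O\big(\nu_a^{-1/11}\Sigma_a\big).
\end{align}
In particular $|r_a|\leq C\Sigma_a$, and \eqref{Sigma} completes the proof.
\end{proof}

\section{The error term as a potential}\label{nonlin}
Our aim is to show that $E$ maps the sequence $r=(r_a)$ into $\cH_\mathbb{C}$, with some room to spare. From \eqref{T1} and \eqref{Sigma} one only gets $\|T_{\alpha m}r_{m,\cdot}\|\leq Cm^{-1/2+\eta}$, which does not even place $Er$ in $L^2(\Omega)$. The improvement comes from \eqref{T2}.

\begin{prop1}\label{key}
For all sufficiently large $m$, uniformly for $\|q\|_{\cH}\leq R$,
\[\|T_{\alpha m}\,r_{m,\cdot}(q)\|\leq Cm^{-s-\epsilon/10}.\]
\end{prop1}
\begin{proof}
We regard all quantities as sequences in $n$, and call a sequence $\delta$ \textit{admissible} if $\|T_{\alpha m}\delta\|\leq Cm^{-1/2-11\epsilon/10}$. By \eqref{T1}, this is the case if $\|\delta/w\|$, or the larger $\|\delta\|$, obeys the same bound. Note that $\nu_a\geq m/2$. Put
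\[K:=m^{3/5},\qquad\Lambda:=m^{9/10},\qquad N_1:=m^{1-8\epsilon},\qquad N_2:=m^{1+4\epsilon}.\]
Let $0\leq\chi\leq1$ be a function supported in $[N_1,2N_2]$, equal to $1$ on $[2N_1,N_2]$, and with Lipschitz constant $1/N_1$. We remove admissible sequences from $r$ in four steps and then treat what is left.

\medskip\noindent\textit{Step 1: reduction to $\chi\sigma$.} For $n\leq2N_1$ one has $w_a^{-1}\leq Cm^{-2\epsilon}$. For $n\geq N_2$ we apply \eqref{Sigma} with $\rho=N_2$. Hence
\[\|(1-\chi)r/w\|\leq Cm^{-1/2-2\epsilon+2\eta}.\]
By \eqref{rem}, $\|r-\sigma\|\leq Cm^{-1/2-1/11+\eta}$. So it remains to consider $\chi\sigma$.

\medskip\noindent\textit{Step 2: large $j$.} By Lemma \ref{Slem} and Lemma \ref{small} (i), the terms of $\sigma_a$ with $|j|>K$ have total $\ell^2$ norm at most
\[Cm^{-1/2+\eta}\sum_{|j|>K}\langle j\rangle^{-2s}\Theta_j\leq Cm^{-1/2-6\epsilon/5+2\eta}.\]
From now on $|j|\leq K$.

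\medskip\noindent\textit{Step 3: high frequencies.} Let $F_j^\Lambda$ be obtained by restricting $\hat F_j$ to $[-\Lambda,\Lambda]$, and put $M_{ab}:=\int F_j^\Lambda e_{ab}\,dt$. Then
\[\|F_j-F_{2m+j}-F_j^\Lambda\|\leq R(\Lambda^{-2/5}+m^{-s})\leq Cm^{-1/20}\langle j\rangle^{-s},\]
because $\Lambda^{2/5}=m^{0.36}$ and $K^s\leq m^{0.31}$. Hence
\[|V_{ab}^2-M_{ab}^2|\leq Cm^{-1/20}\langle j\rangle^{-2s}\|e_{ab}\|^2 .\]
By Lemma \ref{Slem}, replacing $V_{ab}$ by $M_{ab}$ causes an error of $\ell^2$ norm at most $Cm^{-1/2-1/20+\eta}$.

\medskip\noindent\textit{Step 4: large $\omega$.} One has $\|F_j^\Lambda\|_{L^\infty}\leq C\Lambda^{1/10}\|F_j\|_{H^{2/5}}$. For $n\leq2N_2$, Bessel's inequality in $L^2(h^2dt)$ and \eqref{flat} give
\[\sum_l|M_{ab}|^2\leq\int|F_j^\Lambda|^2y_a^2\,dt\leq C\Lambda^{1/5}m^{8\epsilon}.\]
If $|\omega|>\Lambda$, then $|\mu_a^0-\mu_b^0|\geq\Lambda m/2$. So these terms add up to at most $CK\Lambda^{-4/5}m^{-1+8\epsilon}=Cm^{-1.12+8\epsilon}$. On the support of $\chi$ their $\ell^2$ norm is at most $Cm^{-0.62+10\epsilon}$.

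\medskip\noindent\textit{Step 5: the main part.} We are left with $\chi\tilde\sigma$, where
\[\tilde\sigma_n:=-\sum_{|j|\leq K}\;\sum_{l:\;0<|\omega|\leq\Lambda}\frac{M_{ab}^2}{\omega(2\nu_a+\omega)} .\]
Let $N_1/2\leq n\leq3N_2$. For large $m$ we have $\alpha|j|\leq\Lambda$ and $|l|\leq2\Lambda\leq n/2$. So all points $b$ which occur belong to $\bA$, and \textit{neither the range of $(j,l)$ nor the small divisor $\omega$ depends on $n$}. Moreover $w_a,w_b\leq Cm^{2\epsilon}$. Write $a_+=a+(0,1)$ and $b_+=b+(0,1)$. Lemma \ref{L4} and Lemma \ref{shift} give
\[|M_{ab}|\leq C\langle j\rangle^{-s}m^{3\epsilon},\qquad|M_{a_+b_+}-M_{ab}|\leq C\frac{\Lambda}{N_1}\langle j\rangle^{-s}m^{3\epsilon}.\]
The sum of $1/|\omega|$ over the range of $l$ is at most $C\Theta_j\log m$, and $\sum_j\langle j\rangle^{-2s}\Theta_j$ is finite. Thus
\[|\tilde\sigma_n|\leq Cm^{-1+7\epsilon},\qquad|\tilde\sigma_{n+1}-\tilde\sigma_n|\leq C\frac{\Lambda}{N_1}m^{-1+7\epsilon}.\]
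Let $g_n:=\nu_a^{-1/2}\chi(n)\tilde\sigma_n$. For $n\leq3N_2$ we have $p_n\leq CN_2$, and the sum of $1/\nu_a$ over these $n$ is at most $C\log m$. Consequently
\[\|g\|\leq Cm^{-1+8\epsilon},\qquad\mathcal{D}(g)\leq CN_2\frac{\Lambda}{N_1}m^{-1+8\epsilon}=Cm^{-1/10+20\epsilon}.\]
By \eqref{T2}, $\|T_{\alpha m}(\chi\tilde\sigma)\|\leq Cm^{-0.55+14\epsilon}$.

As $\epsilon\leq10^{-3}$ and $\eta\leq\epsilon/100$, all the sequences met in Steps 1--5 are admissible.
\end{proof}

\noindent For a finite set $Z\subset\bA$ which contains all $a$ with $\nu_a<\nu_*$, put
\[\cK_Z(q):=E\big(1_{\bA\setminus Z}\;r(q)\big).\]

\begin{cor1}\label{tail}
(i) $\cK_Z$ is a bounded analytic map from the ball $\|q\|_{\cH}<R$ in $\cH_\mathbb{C}$ into $\cH_\mathbb{C}$, and it is real for real $q$. Its range is relatively compact and its differentials are compact operators.

(ii) For a suitable $Z$, the supremum of $\|\cK_Z\|_{\cH}$ on this ball is as small as we please.
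\end{cor1}
\begin{proof}
Take $Z=\{m\leq m_0,\;n\leq n_0\}$ and let $F_j$ be the coefficients of $\cK_Z(q)$. By Proposition \ref{key}, \eqref{T1} and \eqref{Sigma},
\begin{align*}
m^s\|F_{2m}\|&\leq Cm^{-\epsilon/10},&\|F_{2m}\|_{H^{2/5}}&\leq Cm^{-1/10+\eta}&&(m>m_0),\\
m^s\|F_{2m}\|&\leq Cm_0^s\,n_0^{-1/2+\eta},&\|F_{2m}\|_{H^{2/5}}&\leq Cn_0^{-1/10+\eta}&&(m\leq m_0).
\end{align*}
Also $\nu_a^{1/5}|r_a|\leq C\nu_a^{-3/10+\eta}$. Choosing first $m_0$ and then $n_0$ large proves (ii).

Two maps $\cK_Z$ and $\cK_{Z'}$ differ by a bounded analytic map with values in a finite dimensional space. By (ii), each $\cK_Z$ is therefore a uniform limit of such maps. Together with Cauchy's estimate for the differentials, this gives (i).
\end{proof}

\section{Proof of Theorem \ref{thmC} and Theorem \ref{thmA}}\label{proofs}
\begin{proof}[Proof of Theorem \ref{thmC}]
(i) For real $q$, the number $r_a(q)=\mu_a(q)-\mu_a^0-[q]_a$ is defined for every $a\in\bA$, and it is bounded on bounded sets. Put
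\[\Phi(q):=q+Er(q)=q+\cK_Z(q)+E\big(1_Z\,r(q)\big).\]
By Corollary \ref{tail} this has the stated properties. Uniqueness follows from Corollary \ref{kernel}.

(ii) By Theorem \ref{thmB} and the continuity of the eigenvalues, the potentials with simple spectrum form an open subset of $\cH$. There $\Phi$ is real analytic. Let $\cG$ consist of the points of this subset at which $d\Phi$ is invertible. It is open, and the inverse function theorem applies at each of its points. The differential of a simple eigenvalue with real normalized eigenfunction $\psi$ is $f\mapsto\langle f,\psi^2\rangle$. Hence $dr_a(0)=0$ for all $a$. So $d\Phi(0)=\mathrm{id}$ and $0\in\cG$.

Now let $q\in\cH$ and $R>\|q\|_{\cH}$, and take $Z=\{a:\nu_a<\nu_*\}$. For $0\leq\tau\leq1$, the eigenvalues $\mu_a(\tau q)$, $a\in Z$, stay apart from the rest of the spectrum. By Rellich's theorem (\cite{Ka}, Chapter VII) they can be rearranged into analytic branches $\tilde\mu_a(\tau)$ with $\tilde\mu_a(0)=\mu_a^0$. The corresponding real normalized eigenfunctions $\tilde\psi_a(\tau)$ can be chosen analytic with values in $H^1_0(\Omega)$. The branches are distinct at $\tau=0$, so the spectrum of $L(\tau q)$ is simple for all but finitely many $\tau\in[0,1]$. Define operators on $\cH$ by
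\[A(\tau)f:=f+d\cK_Z(\tau q)f+E\Big(1_Z\big(\langle f,\tilde\psi_a(\tau)^2\rangle-[f]_a\big)_a\Big).\]
Then $A(\tau)-\mathrm{id}$ is compact and extends analytically to a complex neighbourhood of $[0,1]$, and $A(0)=\mathrm{id}$. By the analytic Fredholm theorem, $A(\tau)$ is invertible for all but finitely many $\tau\in[0,1]$.

If the spectrum of $L(\tau q)$ is simple, then $\mu_a(\tau q)=\tilde\mu_{\pi(a)}(\tau)$ for a permutation $\pi$ of $Z$, which we extend by the identity to $\bA$. Let
\[P_\pi f:=f+E\big(([f]_{\pi(a)}-[f]_a)_a\big).\]
This operator keeps the odd part of $f$ and permutes the numbers $[f]_a$. By Corollary \ref{kernel} it has the inverse $P_{\pi^{-1}}$, and $d\Phi(\tau q)=P_\pi A(\tau)$. Thus $\tau q\in\cG$ for all but finitely many $\tau\in[0,1]$. Letting $\tau\to1$ shows that $\cG$ is dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
The two reflections are isometries of $\cH$, so $\cH$ is the direct sum of the closed subspaces of even and of odd functions. By Corollary \ref{kernel}, two potentials are isospectral iff their images under $\Phi$ have the same even part. Since $\Phi$ preserves odd parts and is a diffeomorphism near $q$, both assertions follow. The isospectral set near $q$ is $\{\Phi^{-1}(\Phi(q)+v)\}$, with $v$ small and odd.
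\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose $\epsilon\leq\min(10^{-3},\gamma-\frac12)$. Then $|\delta_a|\leq C|\delta|_\gamma\,\nu_a^{-1-2\epsilon}$. By \eqref{Ebound}, $(v,\delta)\mapsto v+E\delta$ is a bounded linear map into $\cH$.

(i) Use the local inverse of $\Phi$ at $\Phi(0)=0$ to define
\[q:=\Phi^{-1}(v+E\delta).\]
The odd part of $q$ is $v$, and $\mu_a(q)=\mu_a^0+[v+E\delta]_a=\mu_a^0+\delta_a$ for all $a$. So $u:=q-v$ has the required properties.

(ii) Apply Corollary \ref{tail} with $R=\|v\|_{\cH}+2$. By that corollary and \eqref{Ebound}, there is a finite set $Z$ such that
\[\Psi(u):=E\big(1_{\bA\setminus Z}\,\delta\big)-\cK_Z(u+v)\]
has norm at most $1/4$ on the unit ball of even functions in $\cH_\mathbb{C}$. By Cauchy's estimate, $\|d\Psi\|\leq1/2$ on the ball of radius $1/2$. So $\Psi$ is a contraction of the closed real ball of radius $1/2$. Its fixed point $u$ satisfies $[u]_a=\delta_a-r_a(u+v)$ for $a\notin Z$. As $[v]_a=0$, this means that $\mu_a(u+v)=\mu_a^0+\delta_a$ for all $a\notin Z$.
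\end{proof}

\begin{rem1}
Item (i) holds in the same way around any $q\in\cG$, provided that $\gamma\geq\frac12+\epsilon$. For small $(v,\delta)$, the potential $\Phi^{-1}(\Phi(q)+v+E\delta)$ has the eigenvalues $\mu_k(q)+\delta_k$.
\end{rem1}

\section{Appendix A: Wilson polynomials}
We use the following theorem of Wilson \cite{Wi}; see also \cite{KLS}, Section 9.1. Let $a,b,c,d>0$ and $S=a+b+c+d$. The weight
\[W(z)=\Big|\frac{\Gamma(a+iz)\Gamma(b+iz)\Gamma(c+iz)\Gamma(d+iz)}{\Gamma(2iz)}\Big|^2\]
on $(0,\infty)$ has total mass
\[2\pi\,\frac{\Gamma(a+b)\Gamma(a+c)\Gamma(a+d)\Gamma(b+c)\Gamma(b+d)\Gamma(c+d)}{\Gamma(S)} .\]
The Jacobi matrix of its orthonormal polynomials in the variable $z^2$ has the diagonal entries $A_n+C_n-a^2$ and the off-diagonal entries $\sqrt{A_{n-1}C_n}$, where
\begin{align*}
A_n&=\frac{(n+S-1)(n+a+b)(n+a+c)(n+a+d)}{(2n+S-1)(2n+S)},\\
C_n&=\frac{n(n+b+c-1)(n+b+d-1)(n+c+d-1)}{(2n+S-2)(2n+S-1)} .
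\end{align*}

\begin{proof}[Proof of Proposition \ref{orth}]
The beta integral
\[\int h^{2\lambda}e^{-i\xi t}dt=2^{2\lambda-1}\,\frac{|\Gamma(\lambda+i\xi/2)|^2}{\Gamma(2\lambda)}\]
and the normalization of $y_0$ give
\[\hat f_0(\xi)=\frac{\nu_0^{1/2}}{\Gamma(\beta+1)^2}\,\big|\Gamma(\beta+\tfrac12+\tfrac{i\xi}2)\big|^2 .\]
This function is positive, and it decays like $e^{-\pi|\xi|/2}$ times a power of $|\xi|$. Take $a=b=\frac12$ and $c=d=\beta+\frac12$. By the reflection formula,
\[W(z)=2\pi\,\varpi(2z)\,|\Gamma(\beta+\tfrac12+iz)|^4,\]
and the total mass is $\pi\Gamma(\beta+1)^4/\nu_0$. So the image of $\frac12\hat f_0^2\varpi\,d\xi$ under $z=|\xi|/2$ is the probability measure proportional to $W\,dz$. For these parameters,
\[4A_n=\frac{\nu_n+\frac12}{\nu_n}\,p_{n+1}^2,\qquad4C_n=\frac{\nu_n-\frac12}{\nu_n}\,p_n^2 .\]
As $p_{n+1}^2-p_n^2=2\nu_n$, it follows that
\[4(A_n+C_n-a^2)=p_n^2+p_{n+1}^2,\qquad4\sqrt{A_{n-1}C_n}=\vartheta_np_n^2 .\]
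Compare this with the Fourier transform of \eqref{rec}, where $\xi^2=4z^2$. One sees that $(-1)^n\hat f_n/\hat f_0$ is the $n$'th orthonormal polynomial of this probability measure.
\end{proof}

\begin{rem1}
Integral transforms which carry Jacobi polynomials to Wilson polynomials go back to Koornwinder \cite{Ko}. Proposition \ref{orth} is an identity of this kind, and we make no claim of novelty for it.
\end{rem1}

\section{Appendix B: Small divisors}
\begin{lem1}\label{small}
Assume \eqref{dioph} and let $0<\eta<\epsilon$. Then the following estimates hold.
\begin{itemize}
\item[(i)] $\sum_{|j|\geq K}\langle j\rangle^{-2s}\Theta_j\leq CK^{-2\epsilon+\eta}$ for $K\geq1$.
\item[(ii)] $|\mu_a^0-\mu_b^0|\geq c\,\nu_a^{-\eta}$ for $a\neq b$, with $c>0$.
\item[(iii)] $\sum_{b\neq a}\nu_b^{-1/2+\eta}\,|\mu_a^0-\mu_b^0|^{-1}\leq C\nu_a^{-1/2+3\eta}$.
\end{itemize}
\end{lem1}
\begin{proof}
(i) In $\mathbb{R}/\mathbb{Z}$, the points $0$ and $\alpha j$, $N\leq j<2N$, have mutual distances at least $cN^{-1-\eta/2}$. Hence
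\[\sum_{N\leq j<2N}\Theta_j\leq CN^{1+\eta/2}\log(2N).\]
Sum over $N=K,2K,4K,\dots$ and use $2s=1+2\epsilon$.

(ii) One has $|\mu_a^0-\mu_b^0|\geq|\nu_a-\nu_b|\,\nu_a$. If $|\nu_a-\nu_b|<1$, then $\nu_b-\nu_a=\alpha j+l$ with $0<|j|\leq C\nu_a$. So $|\nu_a-\nu_b|\geq c\nu_a^{-1-\eta}$.

(iii) There are $O(\nu_a^2)$ points $b$ with $\nu_a/2\leq\nu_b\leq2\nu_a$. By (ii), their eigenvalues are $c\nu_a^{-\eta}$ apart. They contribute at most $C\nu_a^{-1/2+2\eta}\log(2\nu_a)$. For all other $b$ one has $|\mu_a^0-\mu_b^0|\geq\frac34\max(\nu_a,\nu_b)^2$. Since there are $O(\rho^2)$ points with $\nu_b\leq\rho$, these contribute at most $C\nu_a^{-1/2+\eta}$.
\end{proof}

\end{document}
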